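\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{A Reider-Type Theorem for the Equations of Double Adjoint Embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a numerical criterion, valid on every smooth complex projective surface, for a line bundle $2K+N$ to be normally generated, to be normally presented, and more generally to satisfy property $N_p$ with $p\le5$. For instance, $2K+N$ is normally generated if $N^2\ge22$ and $N$ has degree at least $6$ on every curve. As an application, $2K+mA$ satisfies $N_p$ for every ample $A$ when $m\ge2p+6$ and $p\le 5$.
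\end{abstract}

\section{Introduction}

Let $S$ be a smooth complex projective surface with canonical divisor $K$. Reider's theorem \cite{Reider} says that $K+N$ is very ample as soon as $N^2$ and the degrees of $N$ on curves are moderately large. It is an old problem to find a criterion of the same kind for the equations of the embedded surface; see \cite[\S4]{EL93} and \cite{KL}. The best known prediction is Mukai's conjecture that $K+mA$ satisfies Green's property $N_p$ for $A$ ample and $m\ge p+4$. Caucci and Park \cite{CP} have just disproved it, by finding a surface on which $K+5A$ is not normally generated.

We show that a Reider-type criterion holds on all surfaces once $K$ is replaced by $2K$. For an integer $k\ge2$, we say that an ample $\QQ$-divisor $N$ satisfies $(R_k)$ if $N^2>32k/3$ and there is no effective divisor $C\neq0$ with
\begin{equation}\label{bad}
N\cdot C-2k\ \le\ C^2\ \le\ \tfrac12\,N\cdot C .
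\end{equation}
Note that \eqref{bad} forces $N\cdot C\le4k$.

\begin{theorem}\label{main}
Let $0\le p\le5$, and let $N$ be an ample divisor on $S$ satisfying $(R_{p+2})$. Then $2K+N$ satisfies property $N_p$. It is very ample unless $(S,N)=(\PP^2,\cO(6))$.
\end{theorem}

\begin{corollary}\label{numerical}
For $0\le p\le 5$, the divisor $2K+N$ satisfies $N_p$ in each of the following cases.
\begin{enumerate}
\item $N^2>\frac{32}{3}(p+2)$, and $N\cdot C\ge\frac83(p+2)$ for every irreducible curve $C$.
\item $N=mA+B$, where $A$ is ample, $B$ is nef and $m\ge2p+6$.
\end{enumerate}
\end{corollary}

For example, if $K^2\ge22$ and every curve has canonical degree at least $6$, then the tricanonical embedding of $S$ is projectively normal. If $K^2\geq 33$ and every curve has canonical degree at least $8$, its ideal is generated by quadrics. With one more copy of $K$, the method also gives the Koszul property.

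\begin{theorem}\label{koszul}
Let $N$ be a divisor with $N^2\ge86$ and $N\cdot C\ge11$ for every irreducible curve $C$. Then the section ring of $3K+N$ is Koszul.
\end{theorem}

Theorem \ref{main} falls short of a complete substitute for Mukai's conjecture in two ways. We do not decide whether $K+mA$ is normally generated for some absolute constant $m$, and we do not treat $p>5$. The second restriction comes only from the singularities of the isospectral Hilbert scheme.

Numerical criteria for $N_p$ were known on special classes of surfaces, among them abelian surfaces \cite{KL} and surfaces with numerically trivial canonical bundle \cite{AKL}. The results we know of on arbitrary surfaces start from a globally generated line bundle; see \cite{EL93}, \cite{GP} and \cite{BL}, and \cite{Pareschi} for the Koszul property. Combined with Reider's theorem they give $N_p$ for divisors $aK+bA$ in which $a$ increases with $p$. In particular, the methods of Gallego and Purnaprajna \cite{GP} already reach a number of cases of Corollary \ref{numerical}(2) with $p\le1$, where $2K+N$ is a sum of two base-point-free adjoint divisors. Theorem \ref{main} needs no such decomposition.

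The proof reduces $N_p$ to a vanishing theorem for the ideal of the big diagonal in $S^{p+2}$. Diagonals were first used in this way by Green \cite{Green2}, and were combined with Kodaira-type vanishing in \cite{LPP}. Hilbert schemes were brought into the subject by Voisin \cite{Voisin}. We use the equivariant description of Koszul cohomology from \cite{Yang}, and then pass to Haiman's isospectral Hilbert scheme \cite{Haiman}. The divisor that has to be ample there turns out to be twice one of the nef divisors of Bayer and Macr\`i \cite{BM}. These divisors were computed on Hilbert schemes of surfaces in \cite{BHL}. They involve one half of the canonical class, and this is the source of the multiple $2K$. The stability argument that we need follows the proof of Reider's theorem by Arcara and Bertram \cite{AB}.

Section 2 contains the reduction to the big diagonal. Section 3 constructs the ample divisor, and Section 4 proves the results stated above.

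\section{Koszul Cohomology and the Big Diagonal}

Let $L$ be a line bundle on $S$ and put $V=H^0(L)$. For a line bundle $B$, the Koszul group $K_{p,q}(B,L)$ is the middle cohomology of
\[
\wedge^{p+1}V\otimes H^0(B\otimes L^{q-1})\to\wedge^pV\otimes H^0(B\otimes L^q)\to\wedge^{p-1}V\otimes H^0(B\otimes L^{q+1}).
\]
We say that $L$ satisfies $N_p$ if $K_{i,q}(\cO_S,L)=0$ for all $i\le p$ and $q\ge2$. Thus $N_0$ means that the section ring is generated in degree one, and $N_1$ adds that its relations are generated by quadrics \cite{Green}. An ample line bundle satisfying $N_0$ is very ample.

Put $k=p+2$, and write $(x_0,\dots,x_{p+1})$ for the points of $S^k$. Let $\cI$ be the ideal sheaf of the union $\Sigma$ of the diagonals $x_0=x_i$, and let $\cJ\subset\cI$ be the ideal sheaf of the union of all the diagonals $x_i=x_j$. Both unions carry the reduced structure. The symmetric group $\mathfrak S_{p+1}$ permutes $x_1,\dots,x_{p+1}$, and the superscript ``alt'' will denote the isotypic part of the sign character.

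\begin{theorem}[{\cite[Theorem 3.1]{Yang}}]\label{equivariant}
Suppose that $H^i(L)=H^i(B\otimes L^m)=0$ for all $i,m>0$, and put $\cL=B\boxtimes L^{\boxtimes(p+1)}$. Then $K_{p,1}(B,L)$ is the cokernel of the restriction map
\[
H^0(S^k,\cL)^{\mathrm{alt}}\longrightarrow H^0(\Sigma,\cL|_\Sigma)^{\mathrm{alt}}.
\]
\end{theorem}

Let $S^{[k]}$ be the Hilbert scheme of $k$ points of $S$. For a divisor $D$ on $S$, the class $D^{\boxtimes k}$ descends to the symmetric product, and we write $D_k$ for its pullback to $S^{[k]}$. Let $-\delta$ be the determinant of the tautological bundle with fibres $H^0(\cO_\xi)$. The canonical class of $S^{[k]}$ is $K_k$, and $G_k-\delta$ is ample for every sufficiently ample $G$.

The isospectral Hilbert scheme $X_k$ is the reduced fibre product of $S^k$ and $S^{[k]}$ over the symmetric product. It has projections
\[
\pi\colon X_k\to S^k,\qquad \rho\colon X_k\to S^{[k]},
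\]
with $\rho$ finite. By Haiman \cite{Haiman}, $X_k$ is normal and Gorenstein, and $\pi$ is the blow-up of $\cJ$; see \cite{Scala} for the formulation on an arbitrary surface. Write $\cJ\cO_{X_k}=\cO(-E)$. Then
\begin{equation}\label{canonical}
E\sim\rho^*\delta,\qquad K_{X_k}\sim\rho^*K_k+E .
\end{equation}
Indeed, by normality it suffices to check this where at most two of the points coincide. There $X_k$ is the blow-up of smooth diagonals of codimension two, and $\rho$ is simply ramified along $E$.

\begin{lemma}\label{reduction}
Suppose that $H^i(L^m)=0$ for all $i,m>0$. Let $q\ge2$ and $\cL=L^{q-1}\boxtimes L^{\boxtimes(p+1)}$. If $H^1(X_k,\pi^*\cL(-E))=0$, then $K_{p,q}(\cO_S,L)=0$.
\end{lemma}

\begin{proof}
We have $K_{p,q}(\cO_S,L)=K_{p,1}(L^{q-1},L)$. By Theorem \ref{equivariant}, this group embeds in $H^1(S^k,\cI\otimes\cL)^{\mathrm{alt}}$. An alternating section of $\cL$ over an invariant open set vanishes on the diagonals $x_i=x_j$ with $i,j\ge1$. So $\cI\otimes\cL$ and $\cJ\otimes\cL$ have the same alternating sections over every such set. Computing with a cover by invariant affine open sets gives
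\[
H^1(S^k,\cI\otimes\cL)^{\mathrm{alt}}=H^1(S^k,\cJ\otimes\cL)^{\mathrm{alt}}.
\]
The ideal $\pi_*\cO(-E)$ contains $\cJ$ and vanishes along all the diagonals, so it equals $\cJ$. The Leray spectral sequence therefore embeds $H^1(S^k,\cJ\otimes\cL)$ in $H^1(X_k,\pi^*\cL(-E))$.
\end{proof}

To obtain this vanishing we use two further results.

\begin{theorem}[Scala \cite{Scala}]\label{lc}
The variety $X_k$ is log canonical for $k\le7$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 8.1]{Fujino}}]\label{vanishing}
Let $X$ be a projective log canonical variety, and let $D$ be a Cartier divisor such that $D-K_X$ is ample. Then $H^i(X,D)=0$ for $i>0$.
\end{theorem}

For $p=0$ the variety $X_2$ is the blow-up of $S\times S$ along the diagonal, and ordinary Kodaira vanishing is enough. On the other hand, $X_k$ is not log canonical for $k\ge9$ \cite{Scala}.

\section{An Ample Divisor on the Hilbert Scheme}

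In this section $k\ge2$ is arbitrary. We will prove the following.

\begin{theorem}\label{ample}
If $N$ is an ample $\QQ$-divisor satisfying $(R_k)$, then $(K+N)_k-2\delta$ is ample on $S^{[k]}$.
\end{theorem}

We first recall what we need about stability conditions; a reference is \cite[\S6]{MS}. Put $H=N/2$ and define $t>0$ by
\[
t^2=1-\frac{2k}{H^2}.
\]
The inequality $N^2>32k/3$ says that $t>1/2$. For $F\in D^b(S)$, write
\[
e^H\ch(F)=(r(F),c(F),s(F)).
\]
Let $\mathcal A$ be the tilt of the category of coherent sheaves at the value $0$ of the slope $H\cdot c/r$. Thus $\mathcal A$ consists of the complexes $F$ with cohomology in degrees $-1$ and $0$ such that $\mathcal H^{-1}(F)$ is torsion-free with Harder--Narasimhan slopes $\le0$, and the torsion-free part of $\mathcal H^0(F)$ has Harder--Narasimhan slopes $>0$. Together with the central charge
\[
Z(F)=-s(F)+\frac{t^2H^2}{2}\,r(F)+i\,H\cdot c(F),
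\]
it defines a Bridgeland stability condition $\sigma$. Every $\sigma$-semistable object satisfies the Bogomolov inequality
\begin{equation}\label{bogomolov}
(H\cdot c(F))^2\ge2H^2\,r(F)\,s(F).
\end{equation}
By our choice of $t$,
\begin{equation}\label{real}
\re Z(F)=-\ch_2(F)-H\cdot\ch_1(F)-k\,\ch_0(F).
\end{equation}
If $\xi\subset S$ has length $k$, then its ideal sheaf $\cI_\xi$ lies in $\mathcal A$, and $Z(\cI_\xi)=iH^2$.

\begin{lemma}\label{stable}
If $N$ satisfies $(R_k)$, then $\cI_\xi$ is $\sigma$-semistable for every $\xi\in S^{[k]}$.
\end{lemma}

\begin{proof}
Suppose not, and let $F$ be the first Harder--Narasimhan factor of $\cI_\xi$. We get an exact sequence $0\to F\to\cI_\xi\to Q\to0$ in $\mathcal A$, with $F$ semistable and $\re Z(F)<0$. Taking cohomology sheaves shows that $F$ is a sheaf and that
\[
0\to\mathcal H^{-1}(Q)\to F\to\cI_\xi
\]
is exact. Hence $F$ is torsion-free, of some rank $r\ge1$, and $H\cdot c(F)>0$. Since $\re Z(Q)>0$, we also have $\im Z(Q)>0$. Therefore
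\begin{equation}\label{destabilizing}
0<H\cdot c(F)<H^2,\qquad 2s(F)>r\,t^2H^2 .
\end{equation}
With \eqref{bogomolov} this gives $(H^2)^2>r^2t^2(H^2)^2$. As $t>1/2$, it follows that $r=1$.

The nonzero map $F\to\cI_\xi$ is then injective. So $F=\cI_W(-C)$, with $W$ finite and $C$ effective. We have $c(F)=H-C$ and $2s(F)\le(H-C)^2$, and \eqref{destabilizing} becomes
\[
0<H\cdot C<H^2,\qquad (H-C)^2>H^2-2k .
\]
The second inequality says that $N\cdot C-2k<C^2$. By the first and the Hodge index theorem,
\[
C^2\le\frac{(H\cdot C)^2}{H^2}<H\cdot C=\tfrac12N\cdot C .
\]
Thus $C$ satisfies \eqref{bad}, a contradiction.
\end{proof}

The positivity lemma of Bayer and Macr\`i \cite[Lemma 3.3]{BM} states the following. Let $T$ be a smooth projective curve, and let $\mathcal E\in D^b(S\times T)$ be a family of $\sigma$-semistable objects $\mathcal E_y$. Then
\begin{equation}\label{positivity}
\im\left(-\frac{Z(R\pr_{S*}\mathcal E)}{Z(\mathcal E_y)}\right)\ge0 .
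\end{equation}

\begin{proof}[Proof of Theorem \ref{ample}]
We first show that the class is nef. Let $T\to S^{[k]}$ be a morphism from a smooth projective curve, and let $\Gamma\subset S\times T$ be the corresponding family. Write $\gamma$ for the pushforward to $S$ of the cycle of $\Gamma$. Then
\[
D_k\cdot T=D\cdot\gamma,\qquad \chi(\cO_\Gamma)=k\,\chi(\cO_T)-\delta\cdot T .
\]
By Riemann--Roch on $S$, the Chern character of $R\pr_{S*}\cO_\Gamma$ is $(0,\gamma,\chi(\cO_\Gamma)+\frac12K\cdot\gamma)$. Hence
\[
\ch(R\pr_{S*}\cI_\Gamma)=\chi(\cO_T)\,(1,0,-k)-\bigl(0,\ \gamma,\ \tfrac12K\cdot\gamma-\delta\cdot T\bigr),
\]
and \eqref{real} gives
\[
\re Z(R\pr_{S*}\cI_\Gamma)=\tfrac12K\cdot\gamma+H\cdot\gamma-\delta\cdot T=\tfrac12\bigl((K+N)_k-2\delta\bigr)\cdot T .
\]
By Lemma \ref{stable} we may apply \eqref{positivity} to $\cI_\Gamma$. Since $Z(\cI_\xi)=iH^2$, it says exactly that this number is nonnegative.

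Next we observe that $(R_k)$ is an open condition. If $N'$ is close to $N$, then $2N'-N$ is ample. So an effective divisor that satisfies \eqref{bad} for $N'$ has $N\cdot C\le8k$. Such divisors fall into finitely many numerical classes. Each of these classes strictly violates one of the inequalities \eqref{bad} for $N$, and therefore also for all $N'$ near $N$.

Now fix $G$ with $G_k-\delta$ ample. For a small rational $\varepsilon>0$, define $N'$ by
\[
(1-\varepsilon)(K+N')=K+N-2\varepsilon G .
\]
Then $N'$ is ample and satisfies $(R_k)$, and
\[
(K+N)_k-2\delta=(1-\varepsilon)\bigl((K+N')_k-2\delta\bigr)+2\varepsilon\,(G_k-\delta)
\]
is the sum of a nef class and an ample class.
\end{proof}

\section{Syzygies of $2K+N$}

We need one elementary consequence of the cone theorem. Note that $(R_k)$ implies $(R_{k'})$ for $2\le k'\le k$.

\begin{lemma}\label{cone}
Let $N$ be an ample $\QQ$-divisor satisfying $(R_2)$. Then $K+N$ and $3K+2N$ are ample. If $N$ is integral, then $2K+N$ is ample, except when $(S,N)=(\PP^2,\cO(6))$, where it is trivial.
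\end{lemma}

\begin{proof}
All three classes are positive on the nonzero elements of the closed cone of curves on which $K\ge0$. It remains to test them on the $K$-negative extremal rays. Such a ray is spanned by a $(-1)$-curve, a ruling, or a line in $\PP^2$. In each case we have a smooth rational curve $C$ with $C^2=e\in\{-1,0,1\}$ and $K\cdot C=-2-e$. The inequality $e\le\frac12N\cdot C$ is clear for $e\le0$, and for a line it follows from $N^2>64/3$. So $(R_2)$ gives $N\cdot C>4+e$. Therefore
\[
(K+N)\cdot C>2,\qquad (3K+2N)\cdot C>2-e>0 .
\]
If $N$ is integral, then $N\cdot C\ge5+e$ and $(2K+N)\cdot C\ge1-e$. This degree vanishes only if $C$ is a line in $\PP^2$ and $N\cdot C=6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $L=2K+N$. By Lemma \ref{cone}, $L$ is nef and $L-K$ is ample. Kodaira vanishing gives $H^i(L^m)=0$ for all $i,m>0$.

Since the hypothesis passes to smaller values of $p$, it is enough to prove that $K_{p,q}(\cO_S,L)=0$ for $q\ge2$. Let $k=p+2$ and $\cL=L^{q-1}\boxtimes L^{\boxtimes(p+1)}$. By \eqref{canonical},
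\[
\pi^*\cL-E-K_{X_k}\ \sim\ \rho^*\bigl((K+N)_k-2\delta\bigr)+(q-2)\,\pi^*\pr_0^*L .
\]
The first summand is ample, by Theorem \ref{ample} and the finiteness of $\rho$. The second is nef. As $k\le7$, Theorems \ref{lc} and \ref{vanishing} give $H^1(X_k,\pi^*\cL(-E))=0$, and Lemma \ref{reduction} applies.

Finally, outside the stated exception $L$ is ample. Since it satisfies $N_0$, it is very ample.
\end{proof}

The simpler numerical hypotheses imply $(R_k)$ by the Hodge index theorem.

\begin{lemma}\label{hodge}
An ample $\QQ$-divisor $N$ satisfies $(R_k)$ in each of the following cases.
\begin{enumerate}
\item $N^2>32k/3$, and $N\cdot C\ge8k/3$ for every irreducible curve $C$.
\item $N=mA+B$, where $A$ is an ample integral divisor, $B$ is nef and $m\ge2k+2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $C$ satisfies \eqref{bad}, and put $x=N\cdot C$. Then $x\le4k$, and $C^2\le x^2/N^2$ gives
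\begin{equation}\label{quadratic}
x-\frac{x^2}{N^2}\le2k .
\end{equation}

In the first case $8k/3\le x\le4k$, and the left side of \eqref{quadratic} is strictly larger than $x-3x^2/(32k)$. This function is concave, and takes the values $2k$ and $5k/2$ at the two ends of the interval. This contradicts \eqref{quadratic}.

In the second case put $a=2k+2$. Then $N^2\ge a^2\ge16k>32k/3$, and $a\le x\le4k\le a^2/2$. The function $x-x^2/a^2$ is increasing in this range. So the left side of \eqref{quadratic} is at least $a-1>2k$, again a contradiction.
\end{proof}

Corollary \ref{numerical} follows from Theorem \ref{main} and Lemma \ref{hodge}. In its first case, as in Theorem \ref{koszul}, the divisor $N$ is ample by the Nakai--Moishezon criterion.

For the Koszul property we replace the big diagonal by a chain of diagonals, as in \cite{IM}. Only the case $k=2$ of Theorem \ref{ample} is needed.

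\begin{proof}[Proof of Theorem \ref{koszul}]
By Lemma \ref{hodge}, $N/2$ satisfies $(R_2)$. Put $M=K+N/2$ and $L=3K+N=K+2M$. Both are ample by Lemma \ref{cone}. By Theorem \ref{ample}, the class
\[
P=\pi^*(M\boxtimes M)-2E
\]
is ample on $X_2$.

Let $Y_0=S$. For $r\ge1$, let $Y_r$ be the blow-up of $Y_{r-1}\times S$ along the graph of the last projection $\pr_{r-1}\colon Y_{r-1}\to S$. Thus $Y_r$ is smooth, with projections $\pr_0,\dots,\pr_r$ to $S$. Equivalently,
\[
Y_r=X_2\times_S\cdots\times_SX_2\subset(X_2)^r ,
\]
where the $i$th factor is the blow-up of the diagonal $x_{i-1}=x_i$. Let $E_i$ and $P_i$ be the pullbacks of $E$ and $P$ from the $i$th factor. Then $K_{Y_r}=\sum_{i=0}^r\pr_i^*K+\sum_{i=1}^rE_i$. For $q\ge1$, set
\[
D_{r,q}=\sum_{i=0}^{r-1}\pr_i^*L+q\,\pr_r^*L-\sum_{i=1}^rE_i .
\]
If $r\ge1$, then
\[
D_{r,q}-K_{Y_r}=\sum_{i=1}^rP_i+\pr_0^*M+\pr_r^*M+(q-1)\pr_r^*L .
\]
This is ample, so $H^1(Y_r,D_{r,q})=0$ by Kodaira vanishing.

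The divisor $D_{r,q}+E_r$ is the pullback of $D_{r-1,1}\boxtimes L^q$ from $Y_{r-1}\times S$. Its restriction to the $\PP^1$-bundle $E_r\to Y_{r-1}$ is the pullback of $D_{r-1,q+1}$. Restricting sections to $E_r$ therefore gives exact sequences
\[
0\to H^0(D_{r,q})\to H^0(D_{r-1,1})\otimes H^0(L^q)\to H^0(D_{r-1,q+1})\to0 .
\]

Let $R$ be the section ring of $L$. Let $F_r=\bigoplus_{q\ge1}H^0(D_{r,q})$, with the $q$th summand placed in degree $r+q$, and let $R$ act through $\pr_r$. Then $F_0$ is the irrelevant ideal of $R$. The sequences above assemble to exact sequences of graded $R$-modules
\[
0\to F_r\to H^0(D_{r-1,1})\otimes R(-r)\to F_{r-1}\to0\qquad(r\ge1).
\]
Splicing them gives a linear free resolution of the residue field, so $R$ is Koszul.
\end{proof}

\end{document}
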